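\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\on}{\operatorname}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\tD}{\widetilde{\mathcal D}}
\newcommand{\tA}{\widetilde{\mathcal A}}
\newcommand{\dG}{\breve G}
\newcommand{\rF}{\mathrm F}
\newcommand{\IC}{\on{IC}}
\newcommand{\Mat}{\on{Mat}}
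\newcommand{\Sym}{\on{Sym}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Non-linear Fourier transforms on loop groups]{Non-linear Fourier transforms on loop groups and the local Braverman--Kazhdan conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a de Rham version of the local conjecture of Braverman and Kazhdan. For a complex reductive group $G$ and any representation $\rho$ of its dual group, we construct a Schwartz category attached to the loop group $G((t))$ and an exact, invertible Fourier transform on it. No bound on ramification is imposed. The transform preserves a basic object, which is resolved by the Satake sheaves of the symmetric powers of $\rho$. It satisfies a functional equation whose constant is the de Rham $\varepsilon$-line. For the standard representation of $GL_n$ it is the linear Fourier transform on the loop space of matrices.
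\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a non-archimedean local field with ring of integers $O$. The theory of Godement and Jacquet rests on the Fourier transform on $\Mat_n(K)$. This operator is invertible and equivariant, fixes the characteristic function of $\Mat_n(O)$, and multiplies zeta integrals by the standard $\gamma$-factor.

Let $G$ be a split reductive group and $\rho$ a representation of the dual group $\dG$, positive with respect to a character $\sigma$ of $G$. Braverman and Kazhdan \cite{BK1} proposed that the same picture exists for $(G,\rho)$; see also \cite{BNS,N}. We write their transform as a convolution operator, so that it exchanges $\rho$ and its dual $\rho^*$. The local part of the proposal is then, informally, the following.

\begin{conjecture}\label{conj}
There are spaces $S_\rho$ of half-densities on $G(K)$ such that:
\begin{enumerate}
\item $S_\rho$ contains the compactly supported smooth half-densities;
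\item there is a $G(K)\times G(K)$-equivariant isomorphism $\rF_\rho:S_\rho\to S_{\rho^*}$;
\item $S_\rho$ contains the basic function, with Satake transform $\sum_d\on{tr}\Sym^d\rho$, and $\rF_\rho$ sends it to the basic function of $\rho^*$;
\item $\rF_\rho$ multiplies zeta integrals by the $\gamma$-factor of $\rho$.
\end{enumerate}
\end{conjecture}

For functions, Hsu and Yao \cite{HY} carry out this program assuming the tempered local Langlands correspondence and a hypothesis on $\gamma$-factors.

Geometric work has concentrated on the finite-dimensional analogue \cite{BK2}, in which $\rF_\rho$ is convolution with a gamma sheaf on $G$. Our starting point is Chen's paper \cite{C1}. It proves the acyclicity of gamma $D$-modules and the exactness of the convolution on admissible modules. For $\ell$-adic sheaves see \cite{CN,C2,LL}. Exactness on all $D$-modules on $G$ is due to Gannon and Ginzburg \cite{GG}.

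Conjecture \ref{conj} itself corresponds to the loop group $LG=G((t))$. As far as we know, a categorical theory has been available there only for linear Fourier transforms, notably in the de Rham version of Tate's thesis by Hilburn and Raskin \cite{HR}. In this paper we construct one for all $G$ and $\rho$.

Let $G$ be a connected reductive group over $\bC$. The role of half-densities is played by the abelian category $D(LG)$ of critically twisted $D$-modules on $LG$. These are the modules over the vertex algebra $\cD$ of chiral differential operators on $G$, and they carry two commuting actions of the affine algebra $\widehat\fg$ at the critical level. The role of Langlands parameters is played by $\dG$-opers on the punctured disc. We write $\IC(U)\in D(LG)$ for the Satake object of a representation $U$ of $\dG$, and $\zeta=\det\rho$, which is a central cocharacter of $G$.

\begin{thm}[see Theorems \ref{fourier}, \ref{basic}, \ref{open} and \ref{FE}]\label{main}
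For every finite-dimensional representation $\rho$ of $\dG$ there are a vertex superalgebra $\cW_\rho$, containing two commuting copies of the critical affine vertex algebra, and an exact functor
\[j_*:D(LG)\longrightarrow\cS_\rho:=\cW_\rho\text{-}\mathrm{mod},\]
with the following properties.
\begin{enumerate}
\item Suppose $\rho$ is $\sigma$-positive. Inverting $\sigma$ in $\cW_\rho$ gives the tensor product of $\cD$ with free fermions. The functor $j_*$ is fully faithful on each part of $LG$ where $\sigma$ has a fixed valuation.
\item There is an exact equivalence $\rF_\rho:\cS_\rho\to\cS_{\rho^*}$ which does not change the underlying $\widehat\fg\times\widehat\fg$-module. The composite $\rF_{\rho^*}\rF_\rho$ is translation by $\zeta(-1)$.
\item The basic object $\cW_\rho\in\cS_\rho$ satisfies $\rF_\rho(\cW_\rho)\simeq\cW_{\rho^*}$ and has a resolution
\[0\to\cW_\rho\to j_*\IC(\bC)\to j_*\IC(\rho)\to j_*\IC(\Sym^2\rho)\to\cdots.\]
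\item Let $\chi$ be an oper, with arbitrary singularity, such that $\rho(\chi)$ has no nonzero flat section. There is a zeta functor $Z_\rho(-,\chi)$ on $\cS_\rho$, which sends $j_*N$ to the fibre of $N$ at $\chi$, and
\[Z_{\rho^*}(\rF_\rho S,\chi)\simeq\varepsilon(\rho,\chi)\otimes Z_\rho(S,\chi).\]
Here $\varepsilon(\rho,\chi)$ is the de Rham $\varepsilon$-line of Deligne and Beilinson--Bloch--Esnault. The same holds in families.
\end{enumerate}
\end{thm}

The next result compares the construction with the two theories it should extend.

\begin{thm}[see Theorems \ref{gamma} and \ref{GJ}]\label{comparison}
\leavevmode
\begin{enumerate}
\item Suppose $\rho$ is $\sigma$-positive, with weights $\lambda_1,\dots,\lambda_r$. For generic rational $u$, the transform of the local system $\sigma^u$ on $G[[t]]$ is its translate by $t^\zeta$. On the matrix coefficients of highest weight $\mu$, this identification is multiplication by
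\[(-1)^{\la\zeta,\mu\ra}\prod_i\Gamma(\la\lambda_i,\mu+u\sigma\ra+h_i+1),\]
for explicit integers $h_i$.
\item For the standard representation of $GL_n$, the category $\cS_\rho$ is that of $D$-modules on $\Mat_n((t))$, and $\rF_\rho$ is the linear Fourier transform.
\end{enumerate}
\end{thm}

Up to integer shifts, the product in (1) is the function whose difference equations define the Mellin transform of the gamma $D$-module on the torus \cite[\S4.3]{C1}.

The proofs use the Feigin--Frenkel center where \cite{C1} uses the center of $U(\fg)$. The universal oper has no monodromy on $\cD$. We show that a flat frame $s$ of it can be adjoined to $\cD$, giving a vertex algebra on which $\dG$ acts as a differential Galois group. We then tensor with fermions $c,b$ valued in $\rho,\rho^*$ and pass to the flat frame: $\bar c=s^{-1}c$, $\bar b=bs$. The algebra $\cW_\rho$ retains $\partial\bar c$ and $\bar b$, while $\cW_{\rho^*}$ retains $\bar c$ and $\partial\bar b$. The Fourier transform moves the derivative from one fermion to the other.

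Several of these ideas have precedents. For $GL_1$ our definition is a form of the bosonization of Friedan, Martinec and Shenker \cite{FMS}. Symplectic fermions coupled to flat connections appear in the work of Costello, Creutzig and Gaiotto \cite{CG,CCG}. The extension of $\cD$ is a critical-level relative of the Hecke chiral algebra of Beilinson and Drinfeld and of the kernel algebras of \cite{CrG}. The two embeddings of $\cW_\rho$ are modelled on Teleman's description of Coulomb branches \cite{T}.

The categorical formulation in Theorem \ref{main} is ours. We do not treat the global part of the proposal, that is, Poisson summation. Outside the linear case we do not identify $\cS_\rho$ with $D$-modules on the loop space of a monoid.

Section 2 collects notation and known results. Section 3 constructs the extension of $\cD$. Section 4 defines $\cW_\rho$ and proves parts (1)--(3) of Theorem \ref{main}, and Section 5 proves part (4). Sections 6 and 7 prove Theorem \ref{comparison}.

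\section{Notations}

\subsection{Group data}
Fix a maximal torus and a Borel subgroup of $G$, and let $\breve B=\breve T\breve N\subset\dG$ be the dual data. Weights of $G$ are identified with coweights of $\dG$. Let $\delta$ be the half-sum of the positive roots of $G$, and $w_0$ the longest element of the Weyl group. Let $\cO(G)_\mu$ be the space of matrix coefficients of the irreducible representation of highest weight $\mu$. Put $L^+G=G[[t]]$.

Let $\rho:\dG\to GL(V)$ have a weight basis $e_1,\dots,e_r$ with weights $\lambda_1,\dots,\lambda_r$, so that $\zeta=\sum\lambda_i$. A character $\sigma$ of $G$ is a central cocharacter of $\dG$. We call $\rho$ \emph{$\sigma$-positive} if all $n_i=\la\lambda_i,\sigma\ra$ are positive.

\subsection{Vertex algebras}
Modules are $\bZ/2$-graded, and no other grading or finiteness is required. We write
\[x(z)=\sum x[k]z^k=\sum x_{(k)}z^{-k-1},\]
and $\partial$ for the translation operator. A series is \emph{regular} if it has no negative powers. By skew-symmetry, $x(z)y$ and $y(z)x$ have the same order in $z$. The vectors $x,y$ commute exactly when these series are regular.

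Given commuting fields and finitely many vectors, the coefficients of the fields generate a commutative ring $R$, taken modulo the annihilator of the vectors. The fields then become elements of $R((z))$. Products of commuting fields are understood in this sense.

Let $\cF$ be the vertex superalgebra generated by an odd column vector $c=(c_i)$ and an odd row vector $b=(b_i)$, $1\le i\le r$, whose only singular product is $c_i(z)b_k(w)\sim\delta_{ik}/(z-w)$. Let $\eta=\sum{:}c_ib_i{:}$. The operator $\eta_{(0)}$ is the charge, equal to $1$ on $c$ and $-1$ on $b$. Every $\cF$-module is the tensor product of $\cF$ with its space of vacuum vectors. In particular, a vertex superalgebra containing $\cF$ is the tensor product of $\cF$ and its commutant \cite{GS}.

\subsection{$D$-modules on the loop group}\label{Dmod}
We follow \cite{AG,GMS}. The vertex algebra $\cD$ is universally generated by the commutative algebra $\cO(G)$ and by currents $x\in\fg$ whose level is $-\frac12$ times the Killing form. They satisfy $x(z)f(w)\sim(xf)(w)/(z-w)$, where $\fg$ acts by right translations.

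The algebra $\cD$ is graded by $\bZ_{\ge0}$, with $\cO(G)$ in degree $0$. Its degree $1$ part is an extension of vector fields by $1$-forms. It contains a second set of currents of the same level, which commute with the first and correspond to left translations. We put $D(LG)=\cD$-mod.

Let $\fz\subset\cD$ be the center of the first current algebra. We use the following fact.

\smallskip
\noindent\textbf{(S)} Every $\cD$-module integrable for $L^+G\times L^+G$ is a direct sum of simple modules $\IC_\lambda$. The support of $\IC_\lambda$ is the closure of $L^+G\,t^\lambda L^+G$, and $\IC_0=\cD$. The $\fg[[t]]\times\fg[[t]]$-invariants of $\IC_\lambda$ form a free $\fz$-module of rank $\dim V_\lambda$, where $V_\lambda$ is the irreducible representation of $\dG$ of highest weight $\lambda$.
\smallskip

This combines three results: the comparison with twisted $D$-modules on the affine Grassmannian \cite[Appendix]{AG}; the semisimplicity of the Satake category \cite{MV}; and the theorem that the critically twisted global sections of $\IC_\lambda$ on the Grassmannian form a sum of $\dim V_\lambda$ vacuum modules \cite[\S5]{BD}, \cite{R}. We define $\IC(U)$ additively by $\IC(V_\lambda)=\IC_\lambda$.

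If $\varphi$ is a unit of $R((z))$, then $R$ is a finite product of rings $R_d$ on which $\varphi[d]$ is a unit and the lower coefficients are nilpotent. On $R_d$ the series $\partial\varphi/\varphi$ has residue $d$, and its lower coefficients are nilpotent. Apply this to $\sigma(z)$ and put $J=\sigma^{-1}\partial\sigma$. Every $\cD$-module becomes a sum of eigenspaces $N^{(d)}$ of $J_{(0)}$, with $\sigma[d]$ bijective and $\sigma[k]$ locally nilpotent on $N^{(d)}$ for $k<d$.

On $\cD$ the polar coefficients of both $\sigma(z)$ and $\sigma^{-1}(z)$ lower the degree, so $\cD=\cD^{(0)}$. Hence $J_{(0)}$ commutes with all fields, and $D(LG)$ is a product of categories $D(LG)^{(d)}$.

\subsection{Opers}
By the Feigin--Frenkel theorem \cite{FF}, $\fz$ is freely generated, as a commutative vertex algebra, by the components of the universal oper
\[\nabla=\partial+A,\qquad A=p_{-1}+\sum S_ip_i+a.\]
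Here $p_{-1}$ is the sum of the negative simple root vectors of $\breve\fg$, and the $p_i$ span the Kostant slice. If $[\delta,p_i]=d_ip_i$, then $S_i$ has degree $d_i+1$. The centers of $\fg$ and $\breve\fg$ are dual, and $a$ is minus the canonical element of their tensor product. In particular $\on{tr}\rho(A)=-\zeta$, with $\zeta$ viewed as a current.

Let $\ZZ$ be the polynomial ring on the coefficients of the fields $S_i(z)$ and $a(z)$. An \emph{oper over $R$} is a homomorphism $\ZZ\to R$ under which $A(z)$ becomes a Laurent series. A \emph{flat frame} is an element $s\in\dG(R((z)))$ with $\partial s+As=0$. Two flat frames differ by right multiplication by an element of $\dG(R)$.

We need two theorems of Frenkel and Gaitsgory. They are stated there for simple $\fg$, and we apply them to each simple factor. The central part of (O1) is immediate from the definition of $a$.

\smallskip
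\noindent\textbf{(O1)} \cite[Theorem 1]{FG1} On the Weyl module of highest weight $\mu$, the ring $\ZZ$ acts through the functions on the scheme $\on{Op}^\mu$ of $\mu$-regular opers. These opers have a regular singularity with residue $-\mu-\delta$. They admit a flat frame
\[s=n(z)\,z^\mu\,s_0(z),\qquad n\in\breve N((z)),\quad s_0\in\dG[[z]].\]

\noindent\textbf{(O2)} \cite[Theorem 2.3]{FG2} On a finitely generated $L^+G$-integrable $\widehat\fg$-module, $\ZZ$ acts through a ring over which the oper has a flat frame in the adjoint group of $\dG$.

\section{Flat frames and the vertex algebra $\tD$}

\subsection{The extension}
For a finite-dimensional subspace $E\subset\cD$, let $R_E$ be the quotient of $\ZZ$ by the annihilator of $E$.

\begin{lemma}\label{frame}
The oper over $R_E$ has a flat frame.
\end{lemma}
\begin{proof}
We may enlarge $E$ so that it is stable under $L^+G$. Let $\dG'$ be the product of the adjoint group of $\dG$ and its largest torus quotient. There is a flat frame $s'$ in $\dG'$. For the first factor this is (O2). For the second, the residue of $a(z)$ acts semisimply with cocharacters as eigenvalues, and the lower coefficients act nilpotently, so the equation can be integrated.

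The $\widehat\fg$-module generated by $E$ has a finite filtration by quotients of Weyl modules, and the schemes $\on{Op}^\mu$ are disjoint. By (O1), there is a nilpotent ideal $I\subset R_E$ such that a flat frame in $\dG$ exists over $R_E/I$. After multiplying $s'$ by a constant, we may assume that it reduces to the image of this frame. Since $\dG\to\dG'$ is \'etale and $I((z))$ is nilpotent, $s'$ lifts to $\dG$.
\end{proof}

Flat frames over $R_E$-algebras are therefore represented by an algebra $P_E\simeq R_E\otimes\cO(\dG)$, generated by the coefficients of the universal frame. Put
\[\tD=\varinjlim_E\;P_E\otimes_{R_E}\ZZ E.\]
The transition maps are injective by flatness. The universal frame gives a matrix $s(z)$ of commuting fields on $\tD$, whose coefficients generate $\tD$ from $\cD$. The group $\dG$ acts by $s\mapsto sg$, with invariants $\cD$.

\begin{thm}\label{PV}
The space $\tD$ is a vertex algebra, generated by the subalgebra $\cD$ and the entries of $s$. The group $\dG$ acts by automorphisms, and $s$ commutes with both sets of currents. The grading of $\cD$ extends to a $\frac12\bZ$-grading in which a row of $s$ of weight $\lambda$ has degree $\la\lambda,\delta\ra$.
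\end{thm}

\begin{proof}
We realize $\dG$ as a closed subgroup of some $SL_m$, so that $s$ is a matrix.

\emph{Step 1: two principles.}

(E) Let $X$ be a vector space with commuting fields $s'(z)$ satisfying the equations of $\dG$. Put $A'=-\partial s'\,s'^{-1}$. Then a linear map $\pi:\cD\to X$ with $\pi A(z)=A'(z)\pi$ extends to $\tD$ so that $\pi s(z)=s'(z)\pi$. Indeed, the coefficients of $s'$ generate, modulo the annihilator of $\pi(E)$, an $R_E$-algebra with a flat frame. This algebra receives a map from $P_E$, and we put $\pi(p\otimes v)=p\,\pi(v)$.

(U) Let $B(w_1,\dots,w_k)$ be a formal series of operators on $\tD$ which kills $\cD$. If $\prod(z-w_i)^N[s(z),B]=0$, then $B=0$. Indeed, if $Bx=0$, then $\prod(z-w_i)^NBs(z)x=0$. The series $Bs(z)x$ is bounded below in $z$, so it vanishes. Thus the kernel of $B$ is stable under the coefficients of $s$.

\emph{Step 2: a bound on poles.} Let $v,v'\in\cD$. Choose $N,N'$ so that $z^Ns(z)^{\pm1}v$ and $z^{N'}s(z)^{\pm1}v'$ are regular. We claim that
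\begin{equation}\label{bound}
z^{N'}(z-w)^N\,s(z)\,v(w)v'\quad\text{is regular in }z.
\end{equation}
The argument is a form of Dwork's transfer principle. Consider the parallel transport $K(z',z)=s(z')s(z)^{-1}$. Its Taylor expansion is $K(z+\tau,z)=\sum\tau^nK_n(z)$, where the entries of $K_n$ are differential polynomials in $A$ and hence lie in $\fz$.

For $x\in\cD$ and a polynomial $p$, the commutator formula expresses $p(z-w)[x(z),v(w)]$ linearly through the polar part of $p(y)x(y)v$. The series $(y+\tau)^Ny^NK(y+\tau,y)v$ is regular. Therefore
\[(z+\tau-w)^N(z-w)^N\,[K(z+\tau,z),v(w)]=0.\]
Put $Q=(z'z)^{N'}(z'-w)^N(z-w)^N$. After the substitution $z'=z+\tau$ we obtain
\[Q\,K(z',z)\,v(w)v'=Q\,v(w)K(z',z)v',\]
and the right side is regular in $z$ and $\tau$. Each coefficient of $w$ on the left is the expansion of an element of $\cD[[z,z']][z^{-1},z'^{-1}]$. Expansion at $z'=z$ is injective, so the left side is regular in $z$ and $z'$.

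Multiply on the right by the matrix $s(z)$. Then $Q\,s(z')v(w)v'$ is regular in $z'$. Its coefficient of $z^{N+N'}$ gives \eqref{bound}.

\emph{Step 3: extending $v(w)$.} Fix $v$ and $N$. Let $X\subset\tD((w))$ consist of the $x$ for which $(z-w)^Ns(z)x$ is bounded below in $z$. This space is stable under $w^{\pm1}$ and under the coefficients of $s$. By Step 2 it contains $v(w)\cD$. Define commuting fields on $X$ by
\[s'(z)=(-w+z)^{-N}\cdot\big((z-w)^Ns(z)\big),\]
with the first factor expanded in non-negative powers of $z$.

If $\varphi$ is a polynomial in the entries of $s$ and $\partial s$, then $(z-w)^M\varphi(s')x=(z-w)^M\varphi(s)x$ for large $M$. Multiplication by $z-w$ is injective on $X((z))$. Hence $s'$ satisfies the equations of $\dG$. For the same reason, the locality of $A$ and $v$ in $\cD$ gives $A'(z)v(w)v'=v(w)A(z)v'$.

By (E), $v(w)$ extends to a field on $\tD$ with $v(w)s(z)=s'(z)v(w)$. In particular,
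\[(z-w)^N[s(z),v(w)]=0.\]

\emph{Step 4: the axioms.} Apply (E) to $X=\tD[\epsilon]/\epsilon^2$, $s'(z)=s(z+\epsilon)$ and $\pi=1+\epsilon\partial$. This extends the translation operator to $\tD$, compatibly with $s(z)$.

By (U), the extended fields $v(w)$ are mutually local, are translation covariant, and commute with $\dG$. The oper is regular on the vacuum, so $s(z)1$ is regular. The existence theorem \cite[Theorem 4.5]{K} now makes $\tD$ a vertex algebra.

If $x$ is a current of either set, then $A(z)x$ is regular, and hence so is $s(z)x$. Finally, let $L_0$ be the grading operator of $\cD$. Applying (E) to $\pi=q^{2L_0}$ and $s'(z)=q^{2\delta}s(q^2z)$ extends the grading, and (U) shows that the fields $v(w)$ remain homogeneous.
\end{proof}

\subsection{Isotypic components}
Let $\xi$ be a nonzero $\breve N$-invariant covector of $V_\lambda$. Put $y_\lambda=\xi s$, a row vector with entries in $\tD$.

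\begin{lemma}\label{order}
For $0\neq f\in\cO(G)_\mu$, the series $y_\lambda(z)f$ and $f(z)y_\lambda$ have order exactly $\la w_0\lambda,\mu\ra$.
\end{lemma}
\begin{proof}
By (O1), the universal frame over $P_{\bC f}$ has the form $nz^\mu s_0$. Thus $y_\lambda(z)f=z^{\la w_0\lambda,\mu\ra}\xi s_0(z)f$. The entries of $\xi s_0(0)$ generate the unit ideal, so the leading coefficient is nonzero. The second series is handled by skew-symmetry.
\end{proof}

\begin{prop}\label{satake}
For every representation $U$ of $\dG$, we have $\on{Hom}_{\dG}(U,\tD)\simeq\IC(U)$ as $\cD$-modules.
\end{prop}
\begin{proof}
Let $U=V_\lambda$ and $M=\on{Hom}_{\dG}(U,\tD)$. For $E$ stable under $L^+G\times L^+G$, the space $P_E\otimes_{R_E}\ZZ E$ is equivariantly isomorphic to $\cO(\dG)\otimes\ZZ E$. So $M$ is integrable, and its $\fg[[t]]\times\fg[[t]]$-invariants form a free $\fz$-module of rank $\dim V_\lambda$. By (S), it suffices to show that $\IC_\lambda$ occurs in $M$.

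The row $y_\lambda$ is an element of $M$. Let $\Sigma$ be the set of $\lambda'$ for which it has a nonzero component in a copy of $\IC_{\lambda'}$. The vectors on which a coefficient $f[k]$ is nilpotent form a $\cD$-submodule. Hence $f[k]$ is nilpotent on a nonzero vector of $\IC_{\lambda'}$ exactly when it vanishes on $L^+G\,t^{\lambda'}L^+G$.

On this double coset, the least order of a function in $\cO(G)_\mu$ is $\la w_0\lambda',\mu\ra$. Lemma \ref{order} therefore gives
\[\la w_0\lambda',\mu\ra\ge\la w_0\lambda,\mu\ra\qquad\text{for }\lambda'\in\Sigma\text{ and all dominant }\mu.\]
Now take $\mu$ regular, and let $f\in\cO(G)_\mu$ be a highest vector. Then $f^k\in\cO(G)_{k\mu}$ for all $k$. By Lemma \ref{order}, $f[\la w_0\lambda,\mu\ra]$ is not nilpotent on $y_\lambda$. So equality holds above for this $\mu$ and some $\lambda'\in\Sigma$. Since $\mu$ is regular, $\lambda'=\lambda$.
\end{proof}

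\section{Schwartz categories and non-linear Fourier transforms}

\subsection{The algebra $\cW_\rho$}
From now on $s$, $A$ and $\nabla$ are taken in the representation $\rho$, unless stated otherwise. Put $\cA=\cD\otimes\cF$ and $\tA=\tD\otimes\cF$, with $\dG$ acting trivially on $\cF$. Define
\[\bar c=s^{-1}c,\qquad\bar b=bs.\]
The matrix $s(z)^{-1}s(w)$ equals $1$ at $z=w$, so $\bar c$ and $\bar b$ generate a second copy $\bar\cF$ of $\cF$. Hence
\[\tA=\cC\otimes\bar\cF,\]
where $\cC$ is the commutant of $\bar\cF$. It contains $s$ and both sets of currents. The group $\dG$ preserves both factors and acts linearly on $\bar c$ and $\bar b$.

\begin{definition}
Let $\cW_\rho\subset\cA$ be the common kernel of the derivations $\bar b_{i,(0)}:\cA\to\tA$. The \emph{Schwartz category} $\cS_\rho$ is the category of $\cW_\rho$-modules. For $N\in D(LG)$, let $j_*N$ be the restriction of $N\otimes\cF$ to $\cW_\rho$.
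\end{definition}

The space $\bar\cF$ is the exterior algebra on the $\bar c_i[k]$ and $\bar b_i[k]$ with $k\ge0$, and $\bar b_{i,(0)}$ is the derivative with respect to $\bar c_i[0]$. The common kernel of these derivatives is the subalgebra $\bar\cF^+$ generated by $\partial\bar c$ and $\bar b$.

We identify the fermions for $\rho^*$ with those for $\rho$ by exchanging $b$ and $c$. This also exchanges $\bar b$ and $\bar c$. If $\bar\cF^-$ is the subalgebra generated by $\bar c$ and $\partial\bar b$, then
\[\cW_\rho=(\cC\otimes\bar\cF^+)^{\dG},\qquad\cW_{\rho^*}=(\cC\otimes\bar\cF^-)^{\dG}.\]

Let $\bar\eta=\sum{:}\bar c_i\bar b_i{:}$. Since $s(w)s(z)^{-1}=1+(z-w)A+\cdots$, expanding $\sum\bar c_i(z)\bar b_i(w)$ at $z=w$ gives
\begin{equation}\label{charge}
\bar\eta=\eta+\on{tr}A=\eta-\zeta.
\end{equation}

Matrix differential operators $P$ act on row vectors through integration by parts: $(bP)v\equiv b(Pv)$ modulo total derivatives. Thus $b\nabla=-\partial b+bA$.

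\subsection{The Fourier transform}

\begin{thm}\label{fourier}
There is an isomorphism $\Phi_\rho:\cW_\rho\to\cW_{\rho^*}$ which fixes both sets of currents and satisfies
\begin{equation}\label{Phi}
\Phi_\rho(\nabla c)=c,\qquad\Phi_\rho(b)=b\nabla.
\end{equation}
The composite $\Phi_{\rho^*}\Phi_\rho$ is the product of the parity automorphism and translation by $\zeta(-1)$.
\end{thm}
\begin{proof}
The algebra $\bar\cF^+$ is freely generated by $\partial\bar c$ and $\bar b$, and $\bar\cF^-$ is freely generated by $\bar c$ and $-\partial\bar b$. For both pairs the only singular product is $-\delta_{ik}/(z-w)^2$. Hence
\[\partial\bar c\mapsto\bar c,\qquad\bar b\mapsto-\partial\bar b\]
defines a $\dG$-equivariant isomorphism $\bar\cF^+\to\bar\cF^-$. We tensor it with the identity of $\cC$ and take invariants to get $\Phi_\rho$.

The currents and $s$ lie in $\cC$. The formulas \eqref{Phi} follow from $\nabla c=s\,\partial\bar c$ and $b=\bar bs^{-1}$.

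The composite $\Phi_{\rho^*}\Phi_\rho$ is the identity on $\cC$, and is $-1$ on $\partial\bar c$ and $\bar b$. It is therefore $(-1)^{\bar\eta_{(0)}}$. By \eqref{charge} this equals $(-1)^{\eta_{(0)}}(-1)^{\zeta_{(0)}}$.
\end{proof}

We define $\rF_\rho:\cS_\rho\to\cS_{\rho^*}$ by transport of structure along $\Phi_\rho$. Twisting a module by the parity automorphism gives a canonically isomorphic module, so Theorem \ref{main}(2) follows.

Let $H$ be the grading operator of $\tA$ which extends that of $\tD$ and gives $c_i$ and $b_i$ the degrees $\la\lambda_i,\delta\ra$ and $1-\la\lambda_i,\delta\ra$. Then $\bar c$ has degree $0$ and $\bar b$ has degree $1$. The map $\Phi_\rho$ commutes with $\bar\eta_{(0)}$ and $\zeta_{(0)}$, hence with $\eta_{(0)}$. Checking on $\cC$, $\partial\bar c$ and $\bar b$, we also get
\begin{equation}\label{degree}
H\,\Phi_\rho=\Phi_\rho\,(H-\bar\eta_{(0)}).
\end{equation}

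\subsection{The basic object}

\begin{thm}\label{basic}
We have $\rF_\rho(\cW_\rho)\simeq\cW_{\rho^*}$. There is an exact sequence in $\cS_\rho$, with odd differentials after the first map,
\[0\to\cW_\rho\to j_*\IC(\bC)\to j_*\IC(V)\to j_*\IC(\Sym^2V)\to\cdots.\]
\end{thm}
\begin{proof}
The first isomorphism is $\Phi_\rho$. For the second statement, give $\tA\otimes\Sym V^*$ the differential $\sum\bar b_{i,(0)}\otimes e_i^*$. It is $\dG$-equivariant. It is also $\cW_\rho$-linear, since the $\bar b_{i,(0)}$ are derivations killing $\cW_\rho$.

As a vector space, $\tA=\cC\otimes\bar\cF^+\otimes\bigwedge(\bar c_1[0],\dots,\bar c_r[0])$. So the complex is the tensor product of $\cC\otimes\bar\cF^+$ with a Koszul complex, and it resolves $\cC\otimes\bar\cF^+$. Take $\dG$-invariants. The term of degree $d$ becomes $\on{Hom}_{\dG}(\Sym^dV,\tD)\otimes\cF$, which is $j_*\IC(\Sym^dV)$ by Proposition \ref{satake}.
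\end{proof}

\subsection{Inverting $\sigma$}

\begin{thm}\label{open}
Suppose $\rho$ is $\sigma$-positive. Then $\sigma\in\cW_\rho$ and $\cA=\bigcup_m\sigma[0]^{-m}\cW_\rho$. The functor $j_*$ is fully faithful on each $D(LG)^{(d)}$.
\end{thm}
\begin{proof}
The vectors $\sigma^{\pm1}$ are killed by $[\fg,\fg][[t]]$, and $a(z)\sigma^{\pm1}=(\mp\sigma/z+\text{regular})\sigma^{\pm1}$. On these vectors the flat frame is therefore $z^{\pm\sigma}$ times a regular frame. In particular $\bar b(z)\sigma$ is regular, so $\sigma\in\cW_\rho$.

Let $\varphi$ be an entry of $s$ in a representation on which $\sigma$ has weight $n$. By skew-symmetry, $\sigma^{\pm1}(z)\varphi\in z^{\pm n}\tD[[z]]$. Hence
\begin{equation}\label{J}
J(z)\varphi=(n/z+\text{regular})\,\varphi.
\end{equation}
Since $J_{(0)}$ is a derivation killing $\cD$, it acts on $\tA$ by the weight of the cocharacter $\sigma$ of $\dG$.

For $x\in\cA$, the vector $\bar b_{i,(0)}x$ has weight $n_i>0$. By \S\ref{Dmod} it is killed by a power of $\sigma[0]$. The operator $\sigma[0]$ commutes with $\bar b_{i,(0)}$, so $\sigma[0]^mx\in\cW_\rho$ for large $m$.

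On any vector of $\cA$, the inverse of $\sigma[0]$ is a polynomial in the coefficients of $\sigma^{\pm1}(z)$. Thus $\cA$ is generated by $\cW_\rho$ and $\sigma^{-1}$.

Now let $N,N'\in D(LG)^{(d)}$. A $\cW_\rho$-linear map $j_*N\to j_*N'$ commutes with the coefficients of $\sigma(z)$ and with $\sigma[d]^{-1}$. It then commutes with $\sigma^{-1}(z)$, which is given on both modules by the same geometric series. So the map is $\cA$-linear, and it comes from a unique map $N\to N'$.
\end{proof}

\section{The local functional equation}

Let $\chi$ be an oper over a commutative $\bC$-algebra $R$. We call it \emph{non-degenerate} if $\nabla$ is a homeomorphism of $V_R((z))$ for the $z$-adic topology. For $R=\bC$, the kernel and cokernel of $\nabla$ have the same finite dimension, so this means that $\rho(\chi)$ has no nonzero flat section. If $\rho$ is $\sigma$-positive, then every oper over $\bC$ becomes non-degenerate after adding $u\sigma/z$, for all but countably many $u\in\bC$.

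A \emph{lattice} is an open bounded submodule $\Lambda\subset V_R((z))$ with projective quotient. Put $\Lambda_0=V_R[[z]]$. For non-degenerate $\chi$, the submodule $\nabla^{-1}\Lambda_0$ is a lattice, and we define the graded line
\[\varepsilon(\rho,\chi)=\det(\nabla^{-1}\Lambda_0/z^m\Lambda_0)\otimes\det(\Lambda_0/z^m\Lambda_0)^{-1},\qquad m\gg0.\]
This is the de Rham $\varepsilon$-line of $\rho(\chi)$ for the form $dz$ \cite{BBE}, up to the convention of passing to the dual line. Over $\bC$ its degree is minus the sum of the rank and the irregularity.

For $S\in\cS_\rho$ put $S_\chi=S\otimes_{\ZZ}R$. The currents and the fields $b$ and $\nabla c$ commute with $\ZZ$, so they act on $S_\chi$. For $v\in V_R((z))$ and $\omega\in V^*_R((z))$, define
\[b\{v\}=\on{Res}\,b(z)v(z),\qquad c\{\omega\}=\on{Res}\,(\omega\nabla^{-1})(z)\,(\nabla c)(z).\]
These operators commute with the currents. They satisfy the Clifford relations, with $[b\{v\},c\{\omega\}]_+=\on{Res}\,\omega v$.

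For a lattice $\Lambda$, let $S_\chi^\Lambda$ be the submodule killed by $b\{\Lambda\}$ and $c\{\Lambda^\perp\}$. The \emph{zeta functor} is
\[Z_\rho(S,\chi)=S_\chi^{\Lambda_0}.\]

\begin{thm}\label{FE}
Let $\chi$ be non-degenerate. There are isomorphisms of $\widehat\fg\times\widehat\fg$-modules over $R$, natural in $N\in D(LG)$ and $S\in\cS_\rho$,
\[Z_\rho(j_*N,\chi)\simeq N\otimes_{\ZZ}R,\qquad Z_{\rho^*}(\rF_\rho S,\chi)\simeq\varepsilon(\rho,\chi)\otimes_RZ_\rho(S,\chi).\]
\end{thm}
\begin{proof}
On $(j_*N)_\chi=(N\otimes_{\ZZ}R)\otimes\cF$, the operators $b\{v\}$ and $c\{\omega\}$ are the usual ones. This gives the first isomorphism.

The modules $(\rF_\rho S)_\chi$ and $S_\chi$ have the same underlying space. By \eqref{Phi}, the field $c$ acts on the former as $\nabla c$ acts on the latter, and $b\nabla$ acts as $b$ does. So the Clifford generators of $(\rF_\rho S)_\chi$ attached to $v$ and $\omega$ are the operators $b\{\nabla^{-1}v\}$ and $c\{\omega\nabla\}$ of $S_\chi$. Since $\Lambda_0^\perp\nabla=(\nabla^{-1}\Lambda_0)^\perp$, we get
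\[Z_{\rho^*}(\rF_\rho S,\chi)=S_\chi^{\nabla^{-1}\Lambda_0}.\]

Let $\Lambda'\subset\Lambda$ be lattices. The vectors killed by $b\{\Lambda'\}$ and $c\{\Lambda^\perp\}$ form a module over the Clifford algebra of $\Lambda/\Lambda'\oplus(\Lambda/\Lambda')^*$. Hence
\[\det(\Lambda/\Lambda')\otimes S_\chi^{\Lambda'}\to S_\chi^\Lambda,\qquad v_1\wedge\dots\wedge v_k\otimes x\mapsto b\{v_1\}\cdots b\{v_k\}x,\]
is an isomorphism. Apply this to $\Lambda'=z^m\Lambda_0$, first with $\Lambda=\Lambda_0$ and then with $\Lambda=\nabla^{-1}\Lambda_0$.
\end{proof}

\section{Gamma factors}

Let $\rho$ be $\sigma$-positive, and let $u$ be a rational number with $un_i\notin\bZ$ for all $i$. Let $\cD\sigma^u$ be the module obtained from $\cD$ by replacing each current $x(z)$ with $x(z)+u\,d\sigma(x)/z$. It is the direct image to $LG$ of the local system $\sigma^u$ on $L^+G$. In its translate $t^\zeta\cD\sigma^u$, the field $f(z)$ is also multiplied by $z^{\la\zeta,\mu\ra}$ for $f\in\cO(G)_\mu$.

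We realize both $j_*(\cD\sigma^u)$ and $j_*(t^\zeta\cD\sigma^u)$ on the space $\cA$. In the second module we let the fermions act by $z^{-1}c(z)$ and $zb(z)$, which changes $\cF$ only by a shift of parity.

Put $h_i=\lceil\la\lambda_i,\delta\ra\rceil$. Let $\Omega\in\cF$ be the nonzero vector, unique up to a scalar, for which all $z^{h_i}c_i(z)\Omega$ and $z^{-h_i}b_i(z)\Omega$ are regular. In both modules, $\cO(G)\otimes\Omega$ is a copy of the $D$-module $\cO(G)\sigma^u$ on $G$.

\begin{thm}\label{gamma}
There is an isomorphism $\rF_\rho\,j_*(\cD\sigma^u)\simeq j_*(t^\zeta\cD\sigma^u)$, unique up to a scalar. Suitably normalized, it acts on $\cO(G)_\mu\otimes\Omega$ by
\[(-1)^{\la\zeta,\mu\ra}\prod_{i=1}^r\Gamma\big(\la\lambda_i,\mu+u\sigma\ra+h_i+1\big).\]
\end{thm}
\begin{proof}
Uniqueness follows from Theorem \ref{open} and the simplicity of $\cD\sigma^u$.

For existence we use Li's twisting operators \cite{Li}. Let $h$ be an even vector with $h(z)h(w)\sim\text{const}/(z-w)^2$. Suppose that $h_{(0)}$ is semisimple with rational eigenvalues, and that $h_{(k)}$ is locally nilpotent for $k>0$. Put
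\[\Delta(h)=z^{h_{(0)}}\exp\Big(-\sum_{k>0}h_{(k)}(-z)^{-k}/k\Big).\]
Replacing $x(z)$ by $(\Delta(h)x)(z)$ turns a possibly twisted module into another one.

Define two twisted actions of $\tA$ on itself:
\[Y(x,z)=(\Delta(uJ)x)(z),\qquad Y'(x,z)=(\Delta(uJ)\Delta(-\bar\eta)x)(z).\]
By \eqref{charge}, their restrictions to $\cA$ are the two modules described above. The two actions agree on $\cC$. By \eqref{J},
\[Y(\bar c_i,z)=z^{-un_i}\bar c_i(z),\qquad Y(\bar b_i,z)=z^{un_i}\bar b_i(z).\]
For $Y'$, these fields are further multiplied by $z^{-1}$ and $z$ respectively.

Let $I$ be the diagonal operator on $\bar\cF$ which fixes the vacuum and satisfies
\[I\,\bar c_i[k]\,I^{-1}=(k-un_i)^{-1}\bar c_i[k],\qquad I\,\bar b_i[-k-1]\,I^{-1}=(k-un_i)\,\bar b_i[-k-1].\]
Extend it to $\tA$ by the identity of $\cC$. It commutes with $\dG$, since $\sigma$ is central. Directly from these formulas,
\[I\,Y(\partial\bar c,z)\,I^{-1}=Y'(\bar c,z),\qquad I\,Y(\bar b,z)\,I^{-1}=Y'(-\partial\bar b,z).\]
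For $x\in\cC$, the field $Y(x,z)$ supercommutes with all coefficients of $\bar c$ and $\bar b$, and so commutes with $I$. It follows that $I\,Y(x,z)\,I^{-1}=Y'(\Phi_\rho x,z)$ for all $x\in\cW_\rho$. Thus the restriction of $I$ to $\cA$ is the required isomorphism.

It remains to compute $I$ on $\cO(G)_\mu\otimes\Omega$. Let $\kappa$ be the diagonal matrix with entries $h_i-\la\lambda_i,\delta\ra$. It commutes with $\rho(\dG)$. Regrade $\cF$ so that $c_i$ and $b_i$ have degrees $\frac12+h_i$ and $\frac12-h_i$. The vectors $\bar c_i,\bar b_i$ remain homogeneous, so $I$ preserves degrees. The lowest piece of $\cA$ is now $\cO(G)\otimes\Omega$. As $I$ commutes with $G\times G$, it acts on $\cO(G)_\mu\otimes\Omega$ by a scalar.

Take $0\ne f\in\cO(G)_\mu$. The ring $R_{\bC f}$ is non-negatively graded, with $\bC$ in degree $0$. The operator $I$ preserves $P_{\bC f}f\otimes\cF$ and is $P_{\bC f}$-linear. We may therefore compute the scalar after specializing to a flat frame of the oper given by the augmentation of $R_{\bC f}$.

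This oper is homogeneous, so $z^\delta\nabla z^{-\delta}=\partial+B/z$ with $B$ constant. By (O1), $B$ is conjugate to $-\mu-\delta$. We can thus take $s=z^{-\delta}g\,z^{\mu+\delta}$ with $g\in\dG$. Then
\[z^{\mu+\delta+\kappa}\,\bar c=g^{-1}z^{\delta+\kappa}c,\qquad\bar b\,z^{-\mu-\delta-\kappa}=b\,z^{-\delta-\kappa}g.\]
Put $m_i=\la\lambda_i,\mu\ra+h_i$. The series $z^{m_i}\bar c_i(z)\Omega$ and $z^{-m_i}\bar b_i(z)\Omega$ are regular.

So $\Omega$ is a monomial in $\bar\cF$. Its $i$-th factor is $\bar b_i[0]\cdots\bar b_i[m_i-1]$ if $m_i\ge0$, and $\bar c_i[0]\cdots\bar c_i[-m_i-1]$ if $m_i<0$. In both cases $I$ multiplies this factor by
\[(-1)^{m_i}\,\Gamma(un_i+m_i+1)/\Gamma(un_i+1).\]
The product over $i$ is the stated expression, up to a constant independent of $\mu$.
\end{proof}

\section{The Godement--Jacquet case}

Let $G=GL_n$, let $\rho$ be the standard representation, and let $\sigma=\det$. Let $\cB$ be the $\beta\gamma$-system of $\Mat_n$. It is generated by the entries $\gamma_{ik}$ of $g\in G$ and by vectors $\beta_{ik}$ with $\beta_{ik}(z)\gamma_{lm}(w)\sim\delta_{il}\delta_{km}/(z-w)$. Its modules are the $D$-modules on $\Mat_n((t))$ \cite[\S2]{AG}. Let $\cB^\vee$ be the same algebra for the dual space, with coordinates $\gamma^\vee=g^{-1}$.

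\begin{thm}\label{GJ}
The algebras $\cW_\rho$ and $\cW_{\rho^*}$ are the tensor products of $\cB$ and $\cB^\vee$, respectively, with $n$ pairs of free fermions. The map $\Phi_\rho$ is the tensor product of an isomorphism of the fermions and a linear Fourier isomorphism
\[\beta_{ik}\mapsto\theta\,\gamma^\vee_{ki},\qquad\gamma_{ik}\mapsto-\theta^{-1}\beta^\vee_{ki},\qquad\theta\in\bC^\times.\]
\end{thm}

\begin{proof}
For a set $\Sigma$ of indices, let $\cF(\Sigma)\subset\cF$ be generated by the $b_i,c_i$ with $i\in\Sigma$.

\emph{Step 1: changes of frame.} Let $P$ be an upper unitriangular matrix over $\fz[\partial]$ whose $(i,k)$ entry has degree $k-i$. We claim that there is an automorphism $\alpha_P$ of $\tA$ with
\[\alpha_P(c)=Pc,\qquad\alpha_P(b)=bP^{-1},\]
which fixes $s$ and the currents and commutes with $\dG$, $H$ and $\eta_{(0)}$.

It is enough to treat an elementary matrix $1+\varphi\partial^mE_{ik}$, with $\varphi\in\fz$ and $i<k$. We exponentiate a suitable sign times $X=(b_i\varphi\,\partial^mc_k)_{(0)}$. To see that $X$ is locally nilpotent on $N\otimes\cF$ for every $\cD$-module $N$, fix a vector. Then $X^p$ raises its energy in $\cF$ by at most a constant times $p$. It also changes the charges of the $i$-th and $k$-th pairs by $\mp p$, which requires energy of order $p^2$. So $X^p$ kills the vector for large $p$.

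\emph{Step 2: reduction to one pair of fermions.} The matrix $\nabla$ has entries $1$ on the subdiagonal and $0$ below it. Using these entries as pivots, we write
\[\nabla=Q\nabla^\circ P.\]
Here $P$ and $Q$ are as in Step 1. The only nonzero entries of $\nabla^\circ$ are the subdiagonal $1$'s and the entry in position $(1,n)$.

Let $y$ be the last row of $s$, and $y^*$ the first column of $s^{-1}$. From $\nabla s=0$ and $s^{-1}\nabla=0$ we get $Ps=(0,\dots,0,y)^t$ and $s^{-1}Q=(y^*,0,\dots,0)$. Modulo total derivatives, therefore, $\bar b\equiv\alpha_P(b_ny)$ and $\bar c\equiv\alpha_{Q^{-1}}(y^*c_1)$. Put
\[\cW^+=\ker(b_ny)_{(0)}\subset\cD\otimes\cF(n),\qquad\cW^-=\ker(y^*c_1)_{(0)}\subset\cD\otimes\cF(1).\]
Then
\[\cW_\rho=\alpha_P\big(\cW^+\otimes\cF(1,\dots,n-1)\big),\qquad\cW_{\rho^*}=\alpha_{Q^{-1}}\big(\cW^-\otimes\cF(2,\dots,n)\big).\]

For $i<n$ we have $(Pc)_i=(Q^{-1}\nabla c)_{i+1}$ and $(b\nabla P^{-1})_i=(bQ)_{i+1}$. By \eqref{Phi}, the map $\alpha_{Q^{-1}}^{-1}\Phi_\rho\alpha_P$ sends $c_i,b_i$ to $c_{i+1},b_{i+1}$. Passing to commutants, it restricts to an isomorphism $\Phi_1:\cW^+\to\cW^-$. This isomorphism fixes the currents, preserves the charge, and satisfies \eqref{degree}, with $\bar\eta_{(0)}=\eta_{(0)}-\zeta_{(0)}$.

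\emph{Step 3: comparison with $\cB[\sigma^{-1}]$.} Let $\cB[\sigma^{-1}]$ be the restriction of $\cB$ to $GL_n\subset\Mat_n$. Let $\cF'$ be a pair of fermions $c',b'$, with current $\eta'$.

The currents $x^{\cB}\in\cB$ for right multiplication have level $-n\on{tr}(x_1x_2)$. Hence the currents $x^{\cB}+\on{tr}(x)\eta'$ have the critical level $-n\on{tr}(x_1x_2)+\on{tr}(x_1)\on{tr}(x_2)$. They and $\cO(G)$ commute with the fermion pair $\sigma^{-1}c'$, $\sigma b'$. We obtain a homomorphism
\[\cD\otimes\cF(n)\to\cB[\sigma^{-1}]\otimes\cF',\qquad c_n\mapsto\sigma^{-1}c',\quad b_n\mapsto\sigma b'.\]
It is injective because the source is simple. It is surjective because its image contains $\cO(G)$, $\cF'$ and the $x^{\cB}$, which generate the target. We identify the two algebras. The current $\eta_n={:}c_nb_n{:}$ becomes $\eta'-J$.

By Lemma \ref{order}, $y(z)f$ has order $\mu_n$ for $0\neq f\in\cO(G)_\mu$. Therefore
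\begin{equation}\label{poly}
\cW^+\cap\cO(G)=\bigoplus_{\mu_n\ge0}\cO(G)_\mu=\cO(\Mat_n).
\end{equation}
The series $y(z)\sigma^{\pm1}$ have order $\pm1$, while $b_n(z)c_n$ and $b_n(z)b_n$ have orders $-1$ and $1$. So $c'=\sigma c_n$ and $b'=\sigma^{-1}b_n$ lie in $\cW^+$. Symmetrically, $\cW^-$ contains the entries of $\gamma^\vee$.

\emph{Step 4: the vectors $\beta$.} Let $v$ be the preimage under $\Phi_1$ of an entry of $\gamma^\vee$. It has charge $0$, satisfies $\zeta_{(0)}v=-v$, and is killed by $x_{(1)}$ for every current $x$. By \eqref{degree} it has degree $1$.

Thus $v_{(0)}$ acts on $\cO(G)$ as a vector field. This field preserves $\cO(\Mat_n)$, by \eqref{poly}, and lowers polynomial degree by one. It is therefore constant. Let $v_0$ be the corresponding linear combination of the $\beta_{ik}$. Then
\[v-v_0=\omega+f\eta_n\]
for a $1$-form $\omega$ and a function $f$ on $G$.

The operator $x_{(1)}$ kills $v$, $v_0$ and $f\eta_n$, and contracts $\omega$ with the vector field $x$. Hence $\omega=0$. Next, $b'_{(0)}c'_{(0)}v=\pm f$ lies in $\cW^+$. So $f$ is a polynomial, homogeneous of degree $-1$, and thus $f=0$.

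We have shown that $\Phi_1^{-1}$ maps the span of the $\gamma^\vee_{ki}$ into the span of the $\beta_{ik}$. By dimension it maps onto this span. In particular, $\cW^+\supset\cB\otimes\cF'$.

\emph{Step 5: conclusion.} Write $\cW^+=\mathcal K\otimes\cF'$ with $\cB\subset\mathcal K\subset\cB[\sigma^{-1}]$. The quotient $\mathcal K/\cB$ is a $\cB$-module, non-negatively graded by the Virasoro operator $L_0$ of $\cB$. By \eqref{poly} it vanishes in degree $0$. A vector of lowest degree in it is killed by all the modes of $\beta$ and $\gamma$ that lower degree, and hence by $L_0$. So $\mathcal K=\cB$.

Symmetrically, $\cW^-$ is the tensor product of $\cB^\vee$ and one pair of fermions, and $\Phi_1$ maps the span of the $\gamma_{ik}$ onto that of the $\beta^\vee_{ki}$. These spans are irreducible under $G\times G$, so $\Phi_1$ is given on each by a scalar. The relation between $\beta$ and $\gamma$ shows that the product of the two scalars is $-1$. Finally, $\Phi_1$ identifies the commutants of $\cB$ and $\cB^\vee$, which are the remaining fermion pairs.
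\end{proof}

Free fermions do not change the category of modules, so this proves Theorem \ref{comparison}(2). The automorphisms $\alpha_P$ act on all modules, by Step 1. Hence $j_*$ becomes restriction from $\cB[\sigma^{-1}]$ to $\cB$, that is, direct image along $GL_n((t))\to\Mat_n((t))$. The basic object becomes the vacuum module of $\cB$, which is the $\delta$-module of $\Mat_n[[t]]$.

\end{document}
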